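\documentclass[11pt,letterpaper]{amsart}
\usepackage{times,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fol}{Fol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{corE}{Corollary E}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{question}{Question}

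\title[Linear and nilpotent-by-polycyclic groups]{Poisson boundary of linear and nilpotent-by-polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Stability Problem asks whether the Liouville property of a finitely generated group is the same for all simple random walks on it. Erschler and Frisch answered it for linear groups of positive characteristic and conjectured a characterisation of Liouville linear groups in characteristic $0$. We prove this characterisation. More precisely, we decide for every finite second moment measure on a finitely generated linear group whether its Poisson boundary is trivial, and we find the optimal moment conditions. Going beyond linear groups, we show that the Stability Problem has a positive answer for all finitely generated nilpotent-by-polycyclic groups. The proofs rest on two new results: the spaced polynomial conjecture of Erschler, Frisch and Rychnovsky, which we prove in full, and an almost invariance criterion for non-triviality of the boundary.
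\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A random walk on a group is \emph{Liouville} if its bounded harmonic functions are constant, that is, if its Poisson boundary is trivial. It is \emph{simple} if its measure is symmetric, with finite generating support. Kaimanovich and Vershik \cite{KV} showed that simple random walks on $\Z/2\Z\wr\Z^d$ are Liouville exactly when $d\le2$. Erschler and Frisch \cite{EF} extended this to all linear groups of positive characteristic, with $d$ replaced by the Krull dimension of certain metabelian ``blocks'' of the group. In characteristic $0$ the Krull dimension does not decide the question, and blocks of Krull dimension $3$ were left open. Here we settle this case, and then treat extensions of nilpotent groups by polycyclic ones.

We start with the invariant that replaces the Krull dimension. Let $\K$ be a field and $A$ a finitely generated subgroup of $\K^*$. Write $\rk A$ for its torsion-free rank and $\td A$ for the transcendence degree, over the prime field, of the field generated by $A$. Thus $\td A\le\rk A$. Put
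$$
\delta(A)=\begin{cases}\td A&\text{in positive characteristic},\\ \min(\rk A,\ \td A+1)&\text{in characteristic }0.\end{cases}
$$
For a finitely generated group $G_0$ and a homomorphism $\chi:G_0\to\K^*$, put $\delta(\chi)=\delta(\chi(G_0))$ and let $R_\chi$ be the subring generated by $\chi(G_0)$. It is a $G_0$-module via $\chi$. We call $\chi$ a \emph{block character} if $G_0$ has normal subgroups $V\subset U$ such that $U/V$, with the conjugation action, is isomorphic to $R_\chi$.

If $G_0$ consists of upper-triangular matrices, there is an explicit finite list of such characters. Following \cite{EF}, call a pair $i<j$ \emph{validating} if $G_0$ contains a unipotent matrix whose submatrix with rows and columns $i,\dots,j$ differs from the identity exactly in the entry $(i,j)$. The \emph{basic characters} of $G_0$ are $\chi_{i,j}(g)=g_{i,i}/g_{j,j}$, for validating pairs $(i,j)$. The group $R_{\chi_{i,j}}\rtimes\chi_{i,j}(G_0)$ is the basic block of \cite{EF} taken modulo scalar matrices.

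A measure is \emph{irreducible} if its support generates the group, and \emph{non-degenerate} if it does so as a semigroup. Irreducible measures on non-amenable groups have non-trivial boundary. By the theorems of Tits \cite{Tits} and Malcev, a finitely generated amenable linear group has a finite index subgroup which is triangularisable over the algebraic closure. Hence the following theorem covers all remaining finitely generated linear groups.

\begin{thmA}[= Thm \ref{thm:main}]
Let $G$ be finitely generated and let $G_0$ be a subgroup of finite index. Assume either that $G_0$ is upper-triangular and $\mathcal B$ is the set of its basic characters, or that $G_0$ is nilpotent-by-abelian and $\mathcal B$ is the family of all its block characters. Put $\delta=\max_{\chi\in\mathcal B}\delta(\chi)$, and $\delta=0$ if $\mathcal B$ is empty.
\begin{enumerate}
\item If $\delta\ge3$, every irreducible finite entropy measure on $G$ has non-trivial boundary.
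\item Let $\delta\le2$, and let $\mu$ be irreducible with finite moment of order $\max(\delta,1)$. Then $(G,\mu)$ is Liouville if and only if $\chi_*\mu_0$ is centered for all $\chi\in\mathcal B$, where $\mu_0$ is the measure induced on $G_0$. This holds whenever $\mu$ is centered.
\item If $\delta\in\{1,2\}$ and $0<p<\delta$, some symmetric non-degenerate measure on $G$, with finite entropy and finite $p$-th moment, has non-trivial boundary.
\end{enumerate}
\end{thmA}

In particular, Question 1 of \cite{EF} has a positive answer, provided that blocks are taken modulo scalars (Remark \ref{rem:question}). Example \ref{exa:scalars} explains this proviso.

Let us say what was known. For non-degenerate measures, \cite{EF} gives (1) when some block has transcendence degree at least $3$, and for a family of examples of transcendence degree $2$. For centered measures, triviality in (2) is essentially contained in \cite{EF}; see also \cite{BS} for matrices over $\Q$. Erschler, Frisch and Rychnovsky \cite{EFR} proved (1) for the two-dimensional torsion-free Baumslag group, and related the general case to a conjecture on polynomials. They say that $f\in\Z[x_1^{\pm1},\dots,x_d^{\pm1}]$ has the \emph{spaced polynomial property} if, for some $N$, it divides no $u(x_1^N,\dots,x_d^N)$ with $u\ne0$ having coefficients $0,\pm1$. This fails for \emph{generalized cyclotomic} polynomials, that is, for $\pm x^a\Phi(x^b)$ with $\Phi$ cyclotomic and $a,b\in\Z^d$, $b\neq0$. They conjectured that it holds for all other irreducible polynomials, and checked this in one variable and for $1+x-y$. Lind and Schmidt \cite{LS} proved a divisibility theorem for lacunary polynomials which applies when $f$ is \emph{atoral}, meaning that its zero set in the unit torus has codimension at least $2$. We prove the conjecture with no condition on the zero set.

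\begin{thmB}[see Thm \ref{thm:spaced}]
Every irreducible Laurent polynomial with integer coefficients which is not generalized cyclotomic has the spaced polynomial property.
\end{thmB}

Theorem B gives a subgroup of $A$, of rank $\delta(A)$, whose finite subsets have distinct sums. This subgroup may have infinite index, and nothing is claimed about relations between its different cosets. Our \emph{almost invariance criterion} (Theorem \ref{thm:criterion}) needs no information about such relations. It only requires that translation by elements of the subgroup change the distribution of the walk by little.

\subsection{Nilpotent-by-polycyclic groups and the Stability Problem}

The criterion also applies when the acting group is not abelian, and it gives the following restriction on the structure of Liouville groups.

\begin{thmC}[= Thm \ref{thm:polycyclic}]
Let $G$ be a finitely generated virtually nilpotent-by-polycyclic group. If some centered irreducible measure on $G$ with finite second moment is Liouville, then $G$ is virtually nilpotent-by-abelian.
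\end{thmC}

Theorems A and C together imply:

\begin{corD}
Let $G$ be a finitely generated group which is linear over a field, or is virtually nilpotent-by-polycyclic. Then either all centered irreducible measures on $G$ with finite second moment are Liouville, or none is. The first case occurs exactly when $G$ is virtually nilpotent-by-abelian and $\delta\le2$. In particular, the Stability Problem has a positive answer for $G$.
\end{corD}

This includes all finitely generated metabelian groups and, more generally, all finitely generated extensions of one nilpotent group by another. For a recent discussion of the Stability Problem, and for other positive results based on recurrence of centralisers, see Gournay \cite{Gournay}.

We also confirm a second conjecture from the introduction of \cite{EF}.

\begin{corE}[= Cor \ref{cor:folner}]
Simple random walks on a finitely generated group of $2\times2$ matrices over a field have non-trivial boundary if and only if its F{\o}lner function is at least $\exp(cn^3)$, for some $c>0$ and all large $n$.
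\end{corE}

We do not solve the Stability Problem in general, nor for all solvable groups of derived length $3$. We also leave open whether Theorem C holds for the class of measures in Theorem A(1).

\begin{question}
Does Theorem C hold for all irreducible measures of finite entropy?
\end{question}

\section{Definitions, notation and basic facts}

We write $\log$ for the logarithm to base $2$, $|g|$ for word length, and $\|\mu-\nu\|\in[0,1]$ for total variation distance. The letters $c,C$ denote positive constants which may change from line to line. The random walk $(G,\mu)$ is $X_n=g_1\cdots g_n$, $X_0=e$, with independent increments of law $\mu$. The measure is \emph{lazy} if $\mu(e)>0$. It is \emph{centered} if it has finite first moment and every homomorphism $G\to\R$ has mean zero. A $G$-module is an abelian group, written additively, on which $G$ acts by automorphisms.

Let $H$ denote entropy, and put $h(G,\mu)=\lim H(\mu^{*n})/n$. A finite first moment implies finite entropy. We use the entropy criterion \cite{KV,Derriennic}: \emph{an irreducible measure of finite entropy is Liouville if and only if $h(G,\mu)=0$.} The Liouville property passes to quotient groups. Averaging $\mu$ with the point mass at $e$ does not change harmonic functions, so measures can always be made lazy.

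The next two lemmas are standard; for the first, compare \cite{EK}.

\begin{lem}\label{lem:tv}
Let $\mu$ be a lazy irreducible finite entropy measure on a finitely generated group. Then for all $g$ and $n\ge1$
$$\|g\mu^{*n}-\mu^{*n}\|\le C|g|\sqrt{H(\mu^{*n})/n}.$$
\end{lem}

\begin{proof}
The difference $H(\mu^{*(n+1)})-H(\mu^{*n})$ is non-increasing in $n$ \cite{KV}, so it is at most $H(\mu^{*n})/n$. It equals the $\mu$-average over $s$ of the relative entropy of $s\mu^{*n}$ with respect to $\mu^{*(n+1)}$. Pinsker's inequality, applied for $s$ and for $e$, gives the bound for each fixed $s\in\supp\mu$. Finitely many such $s$ generate the group, and the left-hand side is subadditive in $g$ and invariant under inversion.
\end{proof}

Let $G_0$ have finite index in a finitely generated group $G$, and let $\tau\ge1$ be the first return time of $X_n$ to $G_0$. The \emph{induced measure} $\mu_0$ is the law of $X_\tau$.

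\begin{lem}\label{lem:index}
Let $\mu$ be irreducible. Then $\mu_0$ is irreducible on $G_0$, and it is Liouville if and only if $\mu$ is. Each of the following passes from $\mu$ to $\mu_0$: finite entropy, finite first moment, finite second moment, being centered.
\end{lem}

\begin{proof}
The walk on the finite set $G_0\backslash G$ is an irreducible Markov chain with uniform stationary measure. So $\tau$ has exponential tails, and each coset is visited on average once during $[0,\tau)$. The fundamental group of a strongly connected directed graph is generated by directed loops at the base point; hence $\mu_0$ is irreducible. Restriction to $G_0$ is a bijection between the spaces of bounded harmonic functions \cite[Lemma 4.2]{Furstenberg}.

We have $H(\mu_0)\le H(g_1,\dots,g_\tau)=H(\mu)\E\tau$. For $p\geq1$, the $L^p$ norm of $|X_\tau|$ is at most $\sum_i\mathbb P(\tau\ge i)^{1/p}$ times that of $|g_1|$.

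Finally, let $f\in\Hom(G_0,\R)$. Choose coset representatives $r_x$, with $r_{G_0}=e$, and put $b(x,g)=f(r_xgr_{xg}^{-1})$. Then $f(X_\tau)=\sum_{i<\tau}b(G_0X_i,g_{i+1})$. Its mean is therefore the $\mu$-mean of $g\mapsto\sum_xb(x,g)$, and this function is a homomorphism $G\to\R$.
\end{proof}

\begin{defn}
A family of elements of an abelian group is \emph{dissociated} if it satisfies no non-trivial finite relation with coefficients $0,\pm1$. Equivalently, its finite subfamilies have distinct sums. (In \cite{EFR} this is called cube independence.)
\end{defn}

\begin{rem}\label{rem:lacunary}
Let $|\cdot|_w$ be an absolute value on a field. If the numbers $\log|a_i|_w$ differ pairwise by at least $1$, then the $a_i$ are dissociated. Indeed, in any relation the largest term would outweigh all the others together.
\end{rem}

\begin{lem}\label{lem:places}
Let $A\subset\K^*$ be a finitely generated subgroup, and $E$ the field it generates. The maps $a\mapsto\log|a|_w$, for absolute values $w$ of $E$, span $\Hom(A,\R)$.
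\end{lem}

\begin{proof}
Let $E_0$ be the algebraic closure of the prime field in $E$. It is a finite field or a number field. Every element of $E\setminus E_0$ has non-zero order for some discrete valuation trivial on $E_0$. These valuations are integer-valued, so they span the homomorphisms vanishing on $A_0=A\cap E_0$. If $E_0$ is finite, we are done. Otherwise, the absolute values of $E_0$ span $\Hom(A_0,\R)$ by the $S$-unit theorem, and each of them extends to $E$.
\end{proof}

\section{Examples}

The examples below illustrate the theorems and are not used in the proofs. For $A\subset\K^*$, let $G(A)$ be generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and the matrices $\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right)$, $a\in A$. For this group $\delta=\delta(A)$.

\begin{exa}
Let $A=\langle x,y,f\rangle$, where $f\in\Q(x,y)^*$. Simple random walks on $G(A)$ are Liouville if and only if $f=\pm x^ay^b$. The case $f=2$ is in \cite{EF}, and $f=1+x$ is in \cite{EFR}. Over a finite field all these groups are Liouville.
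\end{exa}

\begin{exa}[A toral relation]
The irreducible polynomial $x+x^{-1}+y+y^{-1}+z+z^{-1}-1$ vanishes on a surface in the unit torus, so it is not atoral. By Theorem B it has the spaced polynomial property. If $A$ is generated by $x,y,z$ in the function field of its zero set, then $\delta(A)=3$.
\end{exa}

\begin{exa}[Scalars]\label{exa:scalars}
Adjoin the scalar matrix $2$ to $G(\langle x,y\rangle)\subset GL_2(\Q(x,y))$. The resulting group $(\Z\wr\Z^2)\times\Z$ is its own basic block in the sense of \cite{EF}. It contains $\Z\wr\Z^2$ and is not isomorphic to it, but simple random walks on it are Liouville, since $\delta=2$.
\end{exa}

\begin{exa}
The maps $f(s)\mapsto sf(s)$ and $f(s)\mapsto f(2s)$ define an action of the Heisenberg group on $\Z[1/2][s^{\pm1}]$. Commutators of their powers act as multiplication by powers of $2$, so the semi-direct product is not virtually nilpotent-by-abelian. By Theorem C, simple random walks on it have non-trivial boundary.
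\end{exa}

\section{The spaced polynomial property}

In this section we prove a stronger form of Theorem B. An irreducible polynomial with one term is a prime times a unit, and for it Theorem B is obvious.

\begin{thm}\label{thm:spaced}
Let $f\in\Z[x_1^{\pm1},\dots,x_d^{\pm1}]$ be irreducible, with at least two terms, and not generalized cyclotomic. For every $L$ there is $N$ such that $f$ divides no non-zero integer Laurent polynomial whose coefficients are at most $L$ in absolute value and whose exponents are pairwise at distance at least $N$.
\end{thm}

We will use Kronecker's theorem in several variables \cite{Boyd,Smyth}: \emph{if $f$ is an irreducible integer Laurent polynomial and the mean of $\log|f|$ over the unit torus is zero, then $f$ is generalized cyclotomic.}

Fix $\omega\in\R^d$ with rationally independent coordinates, and call $\omega\cdot n$ the \emph{weight} of $n\in\Z^d$. Distinct exponents have distinct weights. For a formal series $u=\sum u_nx^n$ and $s\ge0$ put
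$$\|u\|_s=\sup_n|u_n|e^{-s\,\omega\cdot n}.$$
For $\xi\in\T^d=(\R/2\pi\Z)^d$ and $z\in\C$ put $\hat u(\xi,z)=\sum u_ne^{i\xi\cdot n-z\,\omega\cdot n}$, whenever this converges absolutely. Then $\|u\|_{\Re z}$ is the supremum of the moduli of the Fourier coefficients of $\hat u(\cdot,z)$.

The point of the following lemma is that its constant does not depend on the number of terms of $q$. Averaging over circles to avoid the zeros of $f$ is a device from the proof of the Ehrenpreis--Malgrange theorem; see \cite[Section 7.3]{Hormander}.

\begin{lem}[Division lemma]\label{lem:division}
Let $f\ne0$ be a Laurent polynomial and $s>0$. There is $C_s$ such that every Laurent polynomial $q$ satisfies
$$\|q\|_s\le C_s\sup_{0\le\sigma\le2s}\|fq\|_\sigma.$$
\end{lem}

\begin{proof}
For each $\xi$, the entire function $\hat f(\xi,\cdot)$ is an exponential sum with distinct frequencies, so it is not identically zero. Hence it has no zero on some circle $|z-s|=r$ with $0<r<s$. The same circle works for all nearby $\xi$. By compactness we obtain radii $r_1,\dots,r_l\in(0,s)$ and a smooth partition of unity $\psi_1,\dots,\psi_l$ on $\T^d$ such that $\hat f(\xi,z)\ne0$ when $\xi\in\supp\psi_j$ and $|z-s|=r_j$. The mean value property of $\hat q(\xi,\cdot)$ gives
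$$
\hat q(\xi,s)=\sum_{j=1}^l\frac1{2\pi}\int_0^{2\pi}\frac{\psi_j(\xi)}{\hat f(\xi,s+r_je^{i\theta})}\ \widehat{fq}(\xi,s+r_je^{i\theta})\,d\theta .
$$
The fraction, extended by zero outside $\supp\psi_j$, is a smooth function of $(\xi,\theta)\in\T^{d+1}$. So the $\ell^1$ norm of its Fourier coefficients in $\xi$ is bounded uniformly in $\theta$. Multiplication by it increases the supremum norm of Fourier coefficients by at most this factor. Since $0<s+r_j\cos\theta<2s$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spaced}]
Suppose that for some $L$ and every $N$ there is a multiple $u^{(N)}=fq^{(N)}$ of the excluded kind, where $q^{(N)}$ has integer coefficients. After multiplying by monomials, we may assume that in $f$ and in each $u^{(N)}$ the exponent of least weight is $0$. Then $\|u^{(N)}\|_\sigma\le L$ for all $\sigma\ge0$. By Lemma \ref{lem:division}, $\|q^{(N)}\|_s\le C_sL$ for all $s>0$.

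Pass to a subsequence along which all coefficients of $q^{(N)}$ converge. The non-zero exponents of $u^{(N)}$ have norm at least $N$. So the limit is a formal series $q$, with integer coefficients, such that
\begin{equation}\label{eq:limit}
fq=b\in\Z\setminus\{0\},\qquad\|q\|_s<\infty\quad\text{for all }s>0.
\end{equation}

\emph{The support of $q$.} Write $f=a(1-g)$, where $a$ is the constant term and all exponents of $g$ have positive weight. Let $P\subset\Z^d$ be the monoid generated by these exponents. It has $O(R^d)$ elements of weight at most $R$. For large $s$ we have $\sum|g_n|e^{-s\,\omega\cdot n}\le1/2$, and hence
$$\Big\|q-\frac ba\sum_{j<l}g^j\Big\|_s=\|g^lq\|_s\le2^{-l}\|q\|_s\longrightarrow0\qquad(l\to\infty).$$
Thus $q$ is supported in $P$.

\emph{The constant term of $f$.} Divide $q$ by the greatest common divisor of its coefficients; this preserves \eqref{eq:limit}, with a new $b$. The coefficients of $f$ are coprime too, since $f$ is irreducible and has at least two terms. Modulo any prime, $f$ and $q$ are therefore non-zero and have terms of least weight, so $fq$ is non-zero. Hence $b=\pm1$. Since $b=aq_0$, we get $a=\pm1$.

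\emph{The zeros of $f$.} For every $s>0$,
$$\sum_n|q_n|e^{-s\,\omega\cdot n}\le\|q\|_{s/2}\sum_{n\in P}e^{-s\,\omega\cdot n/2}<\infty.$$
So $\hat f(\xi,z)\hat q(\xi,z)=b$, and in particular $\hat f(\xi,z)\ne0$, whenever $\Re z>0$. Let $J(z)$ be the mean of $\log|\hat f(\xi,z)|$ over $\xi\in\T^d$. This function is finite and subharmonic on $\C$. It depends only on $s=\Re z$, since changing $\Im z$ translates $\xi$. Hence it is a convex, and so continuous, function of $s\in\R$. For $s>0$ it is harmonic, hence affine, and it tends to $\log|a|=0$ as $s\to\infty$. Therefore $J(0)=0$. By Kronecker's theorem $f$ is generalized cyclotomic, a contradiction.
\end{proof}

\begin{cor}\label{cor:dissociated}
Let $A\subset\K^*$ be a finitely generated subgroup and $\delta=\delta(A)$. There are $a_1,\dots,a_\delta\in A$ such that the family $a_1^{i_1}\cdots a_\delta^{i_\delta}$, $i\in\Z^\delta$, is dissociated in the additive group of $\K$.
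\end{cor}

\begin{proof}
If $\delta=\td A$, take algebraically independent elements. Otherwise the characteristic is $0$ and $\delta=\td A+1\le\rk A$. Choose multiplicatively independent $b_1,\dots,b_\delta\in A$, of which the first $\delta-1$ are algebraically independent. By Gauss's lemma, the ideal of integer Laurent polynomials vanishing at $(b_1,\dots,b_\delta)$ is generated by one irreducible polynomial $f$. It has at least two terms, and multiplicative independence shows that it is not generalized cyclotomic. Take $N$ from Theorem \ref{thm:spaced} with $L=1$, and put $a_i=b_i^N$.
\end{proof}

\section{The almost invariance criterion for non-triviality of the boundary}

Throughout this section $G$ is a finitely generated group, $M$ is an abelian normal subgroup, and $\Gamma$ is the image of $G$ in $\Aut(M)$. We fix $v\in M$ and a lazy irreducible finite entropy measure $\mu$ on $G$. Its image in $\Gamma$ is $\nu$, and $X_n$ denotes the random walk $(\Gamma,\nu)$.

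\begin{thm}[Almost invariance criterion]\label{thm:criterion}
Suppose that there are $t_0,t_1,\ldots\in\Gamma$ and $0<\alpha<\beta$ such that
\begin{enumerate}
\item for every $k$, the $2^k$ elements $t_{k-1}^{e_{k-1}}\cdots t_0^{e_0}v$, $e_i\in\{0,1\}$, form a dissociated family;
\item $\|t_k\nu^{*n}-\nu^{*n}\|\le C2^{\alpha k}n^{-\beta}$ for all $k\ge0$ and $n\ge1$.
\end{enumerate}
Then the Poisson boundary of $(G,\mu)$ is non-trivial.
\end{thm}

We need two lemmas. Take independent random variables $\epsilon_g$, $g\in\Gamma$, uniform on $\{0,1\}$. For finite $F,Y\subset\Gamma$ put
$$\rho(F)=H\Big(\sum_{g\in F}\epsilon_g\,gv\Big),\qquad\rho(F\mid Y)=\rho(F\cup Y)-\rho(Y).$$
We omit braces when listing the elements of a set. Clearly $\rho(gF)=\rho(F)$, and $\rho(F)=|F|$ if the family $(gv)_{g\in F}$ is dissociated. The first lemma is the submodularity of the entropy of independent sums, which goes back to \cite{KV}.

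\begin{lem}\label{lem:submodular}
We have $0\le\rho(F\mid Y)\le|F|$. The quantity $\rho(F\mid Y)$ is non-increasing in $Y$ and subadditive in $F$. Moreover, $\rho(F\mid Y)\le\rho(F\mid Y\cup Y')+|Y'|$.
\end{lem}

\begin{proof}
If $g\in Y$, then $\rho(g\mid Y)=0$. Otherwise $\rho(g\mid Y)$ is the mutual information between $\epsilon_ggv$ and $\epsilon_ggv+\sum_{y\in Y}\epsilon_yyv$. It lies in $[0,1]$, and it does not increase when further independent terms are added to the sum. Adding the elements of $F$ one at a time gives all claims but the last. For the last one, $\rho(F\mid Y)\le\rho(F\cup Y'\mid Y)=\rho(F\mid Y\cup Y')+\rho(Y'\mid Y)$.
\end{proof}

The second lemma is a form of the $\Delta$-restriction entropy estimate of \cite{Erschler04,EF}.

\begin{lem}\label{lem:trace}
If $\E\rho(X_0,\dots,X_{n-1})\ge cn$ for all $n$, then $h(G,\mu)>0$.
\end{lem}

\begin{proof}
Suppose that $h(G,\mu)=0$. By Lemma \ref{lem:tv} there is $m$ with $\|v\mu^{*m}-\mu^{*m}\|<1$. So for some $g\in G$ both $g$ and the product $vg$ lie in $\supp\mu^{*m}$. Hence, for some $p>0$, we can write the increments of the walk $(G,\mu^{*m})$ as $v^{\eta_i\epsilon_i}y_i$, $i\geq0$, as follows. The pairs $(\eta_i,y_i)\in\{0,1\}\times G$ are independent and identically distributed, $\mathbb P(\eta_i=1)=p$, and $y_i=g$ when $\eta_i=1$. The $\epsilon_i$ are uniform on $\{0,1\}$ and independent of everything else.

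Let $Y_i$ be the image of $y_0\cdots y_{i-1}$ in $\Gamma$. The sequence $(Y_i)$ has the law of $(X_{mi})$. Splitting $0,\dots,mn-1$ into residue classes modulo $m$, we obtain
$$\E\rho(Y_0,\dots,Y_{n-1})\ge\tfrac1m\,\E\rho(X_0,\dots,X_{mn-1})\ge cn.$$
The position of the walk $(G,\mu^{*m})$ after $n$ steps is $\big(\sum_{i<n}\eta_i\epsilon_iY_iv\big)\,y_0\cdots y_{n-1}$. Condition on all $(\eta_i,y_i)$. Discarding repeated terms of the sum does not increase its entropy, so Lemma \ref{lem:submodular} gives
$$
H(\mu^{*mn})\ge\E\rho(\{Y_i:i<n,\ \eta_i=1\})\ge\sum_{i<n}\E\big[\eta_i\,\rho(Y_i\mid Y_0,\dots,Y_{i-1})\big].
$$
Since $\eta_i$ is independent of $Y_0,\dots,Y_i$, the last sum equals $p\,\E\rho(Y_0,\dots,Y_{n-1})\ge pcn$. This contradicts $h(G,\mu)=0$.
\end{proof}

Now we prove the theorem. The idea is that a large dissociated set keeps most of its entropy when we condition on a much shorter piece of trajectory. Almost invariance lets us pass from this set to a half of it, and we repeat until a single point is left.

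\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Put $F_0=\{e\}$ and $F_{k+1}=F_k\cup t_kF_k$. By (1), $\rho(F_k)=|F_k|=2^k$. Choose $\gamma$ with $\alpha/\beta<\gamma<1$, and put
$$n_k=\lceil2^{\gamma k}\rceil,\qquad\varepsilon_k=\max_{g\in F_{k+1}}\|g\nu^{*n_k}-\nu^{*n_k}\|.$$
By (2) and the triangle inequality, $\varepsilon_k\le C2^{(\alpha-\beta\gamma)k}$. So we can fix $l$ such that
$$\sum_{k\ge l}\big(\varepsilon_k+2^{-k-1}n_{k+1}\big)\le\tfrac14.$$

Let $K>l$. For $k\le K$ put $Z_k=\{X_i:n_k\le i<n_K\}$ and $\rho_k(F)=\E\rho(F\mid Z_k)$. Let $g\in F_{k+1}$. By the Markov property, the laws of $Z_k$ and $g^{-1}Z_k$ are at total variation distance at most $\varepsilon_k$. Since $\rho(gF\mid Z_k)=\rho(F\mid g^{-1}Z_k)\in[0,|F|]$, we get
\begin{equation}\label{eq:shift}
\rho_k(gF)\le\rho_k(F)+\varepsilon_k|F|\qquad(g\in F_{k+1}).
\end{equation}
For $k<K$, the set $Z_k$ is obtained from $Z_{k+1}$ by adding at most $n_{k+1}$ points. By Lemma \ref{lem:submodular} and \eqref{eq:shift},
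$$\rho_{k+1}(F_{k+1})\le\rho_k(F_k)+\rho_k(t_kF_k)+n_{k+1}\le2\rho_k(F_k)+2^k\varepsilon_k+n_{k+1}.$$
Divide by $2^{k+1}$ and sum over $l\le k<K$. As $Z_K$ is empty, $\rho_K(F_K)=2^K$, and we obtain $2^{-l}\rho_l(F_l)\ge3/4$. Subadditivity and \eqref{eq:shift} give $2^{-l}\rho_l(F_l)\le\rho_l(e)+\varepsilon_l$. Hence $\rho_l(e)\ge1/2$.

Put $m=n_l$. Since $K$ is arbitrary, monotonicity in the condition gives
$$\E\rho(X_0\mid X_m,X_{2m},\dots,X_{jm})\ge\tfrac12\qquad\text{for all }j\ge0.$$
Add the points $X_{jm},X_{(j-1)m},\dots,X_0$ one at a time. By left invariance of $\rho$ and stationarity of the increments, each contributes at least $1/2$ in expectation. Thus $\E\rho(X_0,\dots,X_{n-1})\ge n/(2m)$ for all $n$, and Lemma \ref{lem:trace} applies.
\end{proof}

\section{Triviality of the boundary}

The ideas of this section come from the comparison and cautiousness criteria of \cite{EF}. We give direct proofs of the statements we need, since our measures are not assumed to be non-degenerate. Here $G$ is finitely generated and $X_n$ is the random walk $(G,\mu)$.

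\begin{defn}
For a finite non-empty subset $T$ of a $G$-module $M$, consider the random sumset $\Sigma_n(T)=X_0T+\dots+X_{n-1}T$. We call $M$ \emph{negligible} if $\E\log|\Sigma_n(T)|=o(n)$ for every $T$.
\end{defn}

A module is negligible if and only if its finitely generated submodules are. A module with trivial action is negligible, since then $|\Sigma_n(T)|\le(n+1)^{|T|}$.

\begin{prop}\label{prop:negligible}
Let $\chi:G\to\K^*$ satisfy $\delta(\chi)\le2$. Suppose that $\chi_*\mu$ is centered and has finite moment of order $\delta(\chi)$. Then $\K$, with the action given by $\chi$, is negligible.
\end{prop}

We first bound the size of sumsets in a field. We write $nU$ for $U+\dots+U$, with $n$ summands.

\begin{lem}\label{lem:count}
Let $A\subset\K^*$ be a finitely generated subgroup, $\delta=\delta(A)$, and $U_r=\{0\}\cup\{\pm a:a\in A,\ |a|\le r\}$. For integers $r,n\ge2$ we have $\log|nU_r|\le Cr^\delta\log n$. If $\delta<\rk A$, then $\delta\ge1$ and
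$$\log|nU_r|\le Cr^{\delta-1}(r+\log n).$$
\end{lem}

\begin{proof}
If $\delta=\rk A$, use $|nU_r|\le(n+1)^{|U_r|}$. Let $\delta<\rk A$. Then $A$ is infinite, so $\delta\ge1$, and the second bound implies the first.

Put $d=\td A$. The field generated by $A$ is a finite extension of a field of rational functions in $x_1,\dots,x_d$ over the prime field. Choose a basis of this extension containing $1$. The matrices of multiplication by the generators of $A$ and their inverses have a common denominator $\Delta$. Here numerators and denominator are polynomials over $\Z$ or over $\Z/p\Z$, according to the characteristic. For $u\in nU_r$, the coordinates of $\Delta^ru$ are polynomials of degree at most $Cr$, so they have at most $Cr^d$ coefficients in total. In characteristic $p$ each coefficient takes $p$ values, and $\delta=d$. In characteristic $0$ each is an integer of modulus at most $nC^r$, and $\delta=d+1$. In both cases the bound follows.
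\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:negligible}]
Put $A=\chi(G)$, $\delta=\delta(A)$ and $\Sigma_n=\Sigma_n(\{0,1\})$. Since $\Sigma_n(T)\subset\sum_{u\in T}u\Sigma_n$, it suffices to estimate $|\Sigma_n|$. By the subadditive ergodic theorem, $\frac1n\log|\Sigma_n|$ converges almost surely and in $L^1$ to a constant $\kappa$. We show that $\kappa=0$.

Suppose that $\delta=\rk A$. Then the walk $\chi(X_i)$ is recurrent modulo the finite torsion subgroup of $A$. So the number $R_n$ of points it visits before time $n$ is almost surely $o(n)$; see \cite{Spitzer}. If $a$ is visited $l_a$ times, then $|\Sigma_n|\le\prod_a(1+l_a)\le(1+n/R_n)^{R_n}$. Hence $\kappa=0$.

Suppose that $\delta<\rk A$, and let $\varepsilon>0$. With probability bounded away from $0$ for large $n$, the walk $\chi(X_i)$ stays until time $n$ in the ball of radius $\varepsilon n^{1/\delta}$. This follows from the law of large numbers if $\delta=1$, and from Donsker's theorem if $\delta=2$. On this event Lemma \ref{lem:count} gives $\log|\Sigma_n|\le C\varepsilon^\delta n+o(n)$. So $\kappa\le C\varepsilon^\delta$ for every $\varepsilon>0$.
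\end{proof}

\begin{lem}[Reduction lemma]\label{lem:reduction}
\leavevmode
\begin{enumerate}
\item If $M'\subset M$ are $G$-modules and $M'$, $M/M'$ are negligible, then so is $M$.
\item If $H(\mu)<\infty$ and $M$ is a negligible abelian normal subgroup of $G$, then $h(G,\mu)=h(G/M,\bar\mu)$, where $\bar\mu$ is the projection of $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $T\subset M$ and $\varepsilon>0$. Let $L\subset\Sigma_m(T)$ be a set of representatives of the cosets of $M'$ that meet $\Sigma_m(T)$. Fix $m$ so large that $\E\log|L|\le\varepsilon m$. There is a deterministic finite set $T'$, with $0\in T'\subset M'$, such that $\Sigma_m(T)\subset L+T'$ with probability at least $1-\varepsilon$. On the exceptional event redefine $L=\Sigma_m(T)$. Now the inclusion always holds, and $\E\log|L|\le\varepsilon m(1+\log|T|)$.

Cut the trajectory into pieces of length $m$. We get copies $L_i$ of $L$ such that
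$$\Sigma_{mn}(T)\subset\sum_{i<n}X_{mi}L_i+\Sigma_{mn}(T').$$
Since $M'$ is negligible and $|\Sigma_n(T)|$ is non-decreasing in $n$, it follows that $\limsup\frac1n\E\log|\Sigma_n(T)|\le\varepsilon(1+\log|T|)$.

(2) Fix $m$ and a set-theoretic section $\sigma:G/M\to G$. Write the increments of the walk $(X_{mi})$ as $\xi_i\sigma(y_i)$, where $y_i\in G/M$ has law $\bar\mu^{*m}$ and $\xi_i\in M$ has finite entropy. Then
$$X_{mn}=\Big(\sum_{i<n}X_{mi}\xi_i\Big)\sigma(y_0)\cdots\sigma(y_{n-1}),$$
where the sum is taken in the module $M$. The action of $X_{mi}$ on $M$ depends only on $y_0,\dots,y_{i-1}$. For a finite set $T\subset M$ containing $0$, put $\xi_i'=\xi_i$ if $\xi_i\notin T$, and $\xi_i'=0$ otherwise. Choose $T$ so that $H(\xi_i')\le1$. Given all $y_i$ and $\xi_i'$, the element $X_{mn}$ has at most $|\sum_{i<n}X_{mi}T|\le|\Sigma_{mn}(T)|$ possible values. Hence $H(\mu^{*mn})\le n(H(\bar\mu^{*m})+1)+o(n)$, and so $m\,h(G,\mu)\le H(\bar\mu^{*m})+1$. Letting $m\to\infty$ gives $h(G,\mu)\le h(G/M,\bar\mu)$. The opposite inequality is clear.
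\end{proof}

\section{Linear and nilpotent-by-abelian groups}

Let $G$, $G_0$, $\mathcal B$ and $\delta$ be as in Theorem A. The number $\delta$ is finite, since it is at most the rank of the abelianisation of $G_0$.

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item If $\delta\ge3$, no irreducible finite entropy measure on $G$ is Liouville.
\item If $\delta\le2$, an irreducible measure $\mu$ with finite moment of order $\max(\delta,1)$ is Liouville if and only if $\chi_*\mu_0$ is centered for all $\chi\in\mathcal B$. This holds if $\mu$ is centered.
\item If $\delta\in\{1,2\}$ and $0<p<\delta$, there is a non-Liouville symmetric non-degenerate measure on $G$ with finite entropy and finite $p$-th moment.
\end{enumerate}
\end{thm}

We first record the decomposition into blocks, as in \cite{EF}.

\begin{lem}\label{lem:blocks}
Every $\chi\in\mathcal B$ is a block character. Let $\mu_0$ be a finite entropy measure on $G_0$. If for each $\chi:G_0\to\K^*$ in $\mathcal B$ the module $\K$ is negligible, then $h(G_0,\mu_0)=0$.
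\end{lem}

\begin{proof}
Let $G_0$ be upper-triangular. Taking the submatrix with rows and columns $i,\dots,j$ is a homomorphism. If $(i,j)$ is validating, the image contains a non-trivial elementary matrix with its off-diagonal entry in the corner. The normal closure of this matrix is isomorphic to $R_{\chi_{i,j}}$. This proves the first claim.

List the pairs $i<j$ in order of non-decreasing $j-i$. Let $N_s$ consist of the unipotent elements of $G_0$ whose entries at the first $s$ pairs vanish. Using the homomorphisms above, we see that $N_s$ is normal in $G_0$. If $(i,j)$ is the next pair, the $(i,j)$ entry embeds $N_s/N_{s+1}$ into $\K$, with the action given by $\chi_{i,j}$. This quotient is trivial unless $(i,j)$ is validating. So all these quotients are negligible, and so is the abelian group $G_0/N_0$. Now apply Lemma \ref{lem:reduction}(2) repeatedly.

Let $G_0$ be nilpotent-by-abelian, and put $N=[G_0,G_0]$. The factors of the lower central series of $N$ are modules over the commutative Noetherian ring $\Lambda=\Z[G_0/N]$. A finitely generated submodule of such a factor has a finite filtration with quotients $\Lambda/P$, where $P$ is prime. Each $\Lambda/P$ equals $R_\chi$, for the natural character $\chi$ with values in its field of fractions, and $\chi\in\mathcal B$ by definition. By Lemma \ref{lem:reduction}(1) all the factors are negligible, and we conclude as before.
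\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:index} we can work with $(G_0,\mu_0)$. To prove non-triviality of the boundary we take $\chi\in\mathcal B$, with $U/V\cong R_\chi$, and pass to $G_0/V$. We then use Section 5 with $M=U/V$, $v=1$, $\Gamma=A=\chi(G_0)$ and $\nu=\chi_*\mu_0$, having made $\mu_0$ lazy if necessary.

For $1\le d\le\delta(\chi)$, take $a_1,\dots,a_d$ from Corollary \ref{cor:dissociated} and put
\begin{equation}\label{eq:tk}
t_{dl+i}=a_{i+1}^{2^l}\qquad(l\ge0,\ 0\le i<d).
\end{equation}
By uniqueness of binary expansions, condition (1) of Theorem \ref{thm:criterion} holds.

(1) Take $\chi$ with $\delta(\chi)\ge3$, and $d=3$. Let $s\in\supp\nu$, $s\neq e$. The measure $\nu$ is a convex combination in which the uniform measure on $\{e,s\}$ has positive weight. Let $B_n$ be the binomial number of steps, among the first $n$, drawn from this component. Since $A$ is abelian, and since shifting a symmetric binomial law with $b$ trials by $1$ changes it by $O((1+b)^{-1/2})$, we have
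$$\|s\nu^{*n}-\nu^{*n}\|\le C\,\E(1+B_n)^{-1/2}\le Cn^{-1/2}.$$
By subadditivity, $\|a\nu^{*n}-\nu^{*n}\|\le C|a|n^{-1/2}$ for all $a\in A$. As $|t_k|\le C2^{k/3}$, Theorem \ref{thm:criterion} applies with $\alpha=1/3$ and $\beta=1/2$.

(2) If all $\chi_*\mu_0$ are centered, the boundary is trivial by Proposition \ref{prop:negligible} and Lemma \ref{lem:blocks}. By Lemma \ref{lem:index}, this is the case when $\mu$ is centered.

Suppose that some $\nu=\chi_*\mu_0$ is not centered, and let $X_i$ be the walk $(A,\nu)$. By Lemma \ref{lem:places}, some $\ell=\log|\cdot|_w$ has non-zero $\nu$-mean. By the law of large numbers there is $m$ such that, for each $j$, with probability at least $1/2$ we have $|\ell(X_i)-\ell(X_j)|\ge1$ for all $i\ge j+m$. Consider the multiples $j$ of $m$ for which this happens. The corresponding $X_j$ are dissociated, by Remark \ref{rem:lacunary}. So $\E\rho(X_0,\dots,X_{n-1})\ge n/(2m)$, and Lemma \ref{lem:trace} shows that the boundary is non-trivial.

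(3) Take $\chi$ with $\delta(\chi)=\delta$, and $d=\delta$ in \eqref{eq:tk}. Choose $p'$ and $\beta$ with $p<p'<1/\beta<\delta$, and lift $a_i$ to $b_i\in G_0$. Let $\lambda_j$ be uniform on $\{b_1^{i_1}\cdots b_\delta^{i_\delta}:0\le i_1,\dots,i_\delta<2^j\}$, and let $\check\lambda_j$ be its image under inversion. Let $\sigma$ define a lazy simple random walk on $G$, and let $\mu$ be the probability measure proportional to
$$\sigma+\sum_{j\ge0}2^{-p'j}(\lambda_j+\check\lambda_j).$$
It is symmetric and non-degenerate, and has finite entropy and finite $p$-th moment. For every $j$ we have $\nu\ge c2^{-p'j}\chi_*\lambda_j$. Conditioning on whether this component is used during the first $n$ steps, we get
$$\|t_k\nu^{*n}-\nu^{*n}\|\le\exp(-cn2^{-p'j})+2^{k/\delta-j}.$$
For $j=\lceil\beta\log n\rceil$ this is at most $C2^{k/\delta}n^{-\beta}$, because $p'\beta<1$. Theorem \ref{thm:criterion} applies with $\alpha=1/\delta$.
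\end{proof}

\begin{rem}[Question 1 of \cite{EF}]\label{rem:question}
In characteristic $0$, choose the upper-triangular subgroup $G_0$ so that all groups $\chi_{i,j}(G_0)$ are torsion-free. Suppose that a block $R_\chi\rtimes A$ contains $\Z\wr\Z^2$. The commutator subgroup of this wreath product lies in $R_\chi$ and is a faithful $\Z[\Z^2]$-module, so $\td A\ge2$. If $\rk A=2$, the block is isomorphic to $\Z\wr\Z^2$. Otherwise $\delta(A)\ge3$, and every irreducible finite entropy measure on $G$ has non-trivial boundary, as conjectured.
\end{rem}

\subsection{F{\o}lner functions}

Given a finite symmetric generating set $S$, let $\Fol(n)$ be the least size of a finite non-empty set $F$ with $|Fs\setminus F|\le|F|/n$ for all $s\in S$. If there is no such set, put $\Fol(n)=\infty$. Up to multiplicative constants in the argument and in the value, this function is a quasi-isometry invariant and does not increase on passing to a finitely generated subgroup \cite{Erschler03}.

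\begin{cor}\label{cor:folner}
Let $G\subset GL_2(\K)$ be finitely generated. Simple random walks on $G$ are non-Liouville if and only if $\Fol(n)\ge\exp(cn^3)$ for some $c>0$ and all large $n$.
\end{cor}

\begin{proof}
The claim is clear if $G$ is non-amenable or virtually abelian. So we may assume that $G$ is upper-triangular and that its subgroup $M\subset\K$ of unipotent elements is non-trivial. Put $\chi=\chi_{1,2}$ and $\delta=\delta(\chi)$. If $\delta=0$, then $G$ is virtually abelian, so let $\delta\geq1$. By Theorem \ref{thm:main} it suffices to show that, for large $n$,
$$cn^\delta\le\log\Fol(n)\le Cn^\delta\log n.$$

Let $F$ be as in the definition of $\Fol(n)$. By Corollary \ref{cor:dissociated}, a non-zero element of $M$ has $L\ge cn^\delta$ dissociated conjugates $s_1,\dots,s_L$ of word length at most $n/2$. Then $|F\cap Fs_i|\ge|F|/2$. We argue as in Chang's lemma \cite{Chang}. The function $u\mapsto|F\cap Fu|/|F|$ on $M$ is positive definite, and its sum is at most $|F|$. So it is the Fourier transform of a probability density $\phi\le|F|$ on the compact dual group of $M$. Put $\Psi(\gamma)=\sum_i\Re\gamma(s_i)$, so that $\int\Psi\phi\ge L/2$. For $|y|\le1$ we have $e^{y/2}\le\cosh\frac12+y\sinh\frac12$. Expanding the product and using that the $s_i$ are dissociated, we get $\int e^{\Psi/2}\le(\cosh\frac12)^L\le e^{L/8}$. By Jensen's inequality,
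$$e^{L/4}\le\int e^{\Psi/2}\phi\le|F|e^{L/8}.$$
This proves the lower bound.

For the upper bound, enlarge $G$ to the group generated by the group $D$ of its diagonal parts and by the finite set $T\subset\K$ of unipotent parts of its generators. Take a box $B\subset D$, inside the ball of radius $Cn$, with $|Bs\setminus B|\le|B|/n$ for the generators of $D$. Put $U=\{0\}\cup\pm\chi(B)T$ and $J=n^{\delta+2}$. By Lemma \ref{lem:count}, $\log|JU|\le Cn^\delta\log n$, which is less than $J\log(1+1/n)$ for large $n$. So $|(j+1)U|\le(1+1/n)|jU|$ for some $j<J$. The set $\{ub:u\in jU,\ b\in B\}$ satisfies the F{\o}lner condition and has the required size.
\end{proof}

\section{Nilpotent-by-polycyclic groups}

\begin{thm}\label{thm:polycyclic}
Let $G$ be a finitely generated group which is virtually nilpotent-by-polycyclic but not virtually nilpotent-by-abelian. Then every centered irreducible measure on $G$ with finite second moment has non-trivial boundary.
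\end{thm}

We use the following classical facts. The integral group ring of a polycyclic group is Noetherian \cite{Hall54}. If $N$ is a nilpotent normal subgroup of $L$ and $L/[N,N]$ is nilpotent, then $L$ is nilpotent \cite{Hall58}. Every polycyclic group has a torsion-free finite index subgroup which is isomorphic to a subgroup of some $GL_m(\Z)$ that is triangularisable over $\C$; see \cite{Segal}. We call a polycyclic group \emph{standard} if it is itself of this form and, in addition, is either nilpotent or not virtually nilpotent. Thus every polycyclic group is virtually standard, and the commutator subgroup of a standard group is nilpotent.

\subsection{Reduction to faithful modules}

\begin{lem}\label{lem:faithful}
Let $G$ be as in Theorem \ref{thm:polycyclic}. Some quotient $\bar G$ of a finite index subgroup of $G$ has an abelian normal subgroup $W\ne0$ with the following properties. The image $\Gamma$ of $\bar G$ in $\Aut(W)$ is standard and non-abelian, and no non-trivial normal subgroup of $\Gamma$ fixes a non-zero element of $W$.
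\end{lem}

\begin{proof}
We may assume that $G$ has a nilpotent normal subgroup $N$ with $Q=G/N$ polycyclic. Since $Q$ is finitely presented, $M=N/[N,N]$ is a finitely generated $Q$-module. Hence it is Noetherian over every finite index subgroup of $Q$.

Call a module over a finite index subgroup of $Q$ \emph{triangular} if, for some finite index subgroup $Q_1$ of that subgroup, it is annihilated by a power of the augmentation ideal of $[Q_1,Q_1]$. This property is preserved by quotients and extensions, and it is unaffected by restriction to a finite index subgroup.

The module $M$ is not triangular. Otherwise, choose $Q_1$ as above and standard, and let $L$ be the preimage of $[Q_1,Q_1]$ in $G$. Then $L/[N,N]$ is nilpotent. So $L$ is nilpotent, and $G$ is virtually nilpotent-by-abelian, contrary to the assumption.

Consider all pairs $(Q_0,W)$, where $Q_0$ has finite index in $Q$ and $W$ is a non-triangular subquotient of the $Q_0$-module $M$. Choose one for which the image $\Gamma$ of $Q_0$ in $\Aut(W)$ has the least Hirsch length. By the Noetherian property, $W$ has a largest triangular submodule. After factoring it out, $W$ is non-zero and has no non-zero triangular submodule.

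This remains true when $Q_0$ is replaced by a finite index normal subgroup. Indeed, a triangular submodule for that subgroup has finitely many $Q_0$-translates, and their sum is a triangular $Q_0$-submodule. So we may assume that $\Gamma$ is standard. It is not abelian, since $W$ is not triangular.

Let $A\ne1$ be normal in $\Gamma$. It is infinite, so $\Gamma/A$ has smaller Hirsch length than $\Gamma$. By minimality, the submodule of $A$-fixed elements is triangular, and hence zero. Finally, $W=U/V$ for normal subgroups $V\subset U$ of the preimage $G_0$ of $Q_0$, and we take $\bar G=G_0/V$.
\end{proof}

\subsection{Almost invariance on polycyclic groups}

The entropy bounds in the next proof are well known for simple random walks.

\begin{lem}\label{lem:polytv}
Let $\nu$ be a lazy centered irreducible measure with finite second moment on a standard group $\Gamma$. Then $\|g\nu^{*n}-\nu^{*n}\|\le C|g|n^{-1/4}$. If $\Gamma$ is nilpotent, then $\|g\nu^{*n}-\nu^{*n}\|\le C|g|n^{-2/5}$.
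\end{lem}

\begin{proof}
By Lemma \ref{lem:tv}, it suffices to show that $H(X_n)=O(\sqrt n)$, and that $H(X_n)=O(\log n)$ in the nilpotent case. The latter follows from polynomial growth and $\E|X_n|=O(n)$.

In general, work in a basis of $\C^m$ in which $\Gamma$ is triangular. The sequences $S_i^{(l)}=\log|(X_i)_{l,l}|$ are centered real random walks with finite variance. An entry of $X_n=g_1\cdots g_n$ is a sum of at most $(n+1)^m$ terms. Each term is a product of at most $m$ off-diagonal entries of increments and at most $m$ ratios $(X_j)_{l,l}/(X_i)_{l,l}$. So the logarithm of the modulus of every entry is at most
$$C\Big(1+\log n+\max_{i\le n}|g_i|+\max_{l,\ i\le n}|S_i^{(l)}|\Big).$$
The expectation of this quantity is $O(\sqrt n)$, by Doob's inequality and since $\max_i|g_i|^2\le\sum_i|g_i|^2$. The same bound holds in the integer basis. Let $b\geq0$ be the least integer such that the integer entries of $X_n$ have modulus at most $2^b$. Then $\E b=O(\sqrt n)$, and $H(X_n)\le H(b)+m^2\,\E(b+2)=O(\sqrt n)$.
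\end{proof}

\subsection{Proof of Theorem \ref{thm:polycyclic}}

Take $\bar G$, $W$ and $\Gamma$ from Lemma \ref{lem:faithful}. By Lemma \ref{lem:index}, it is enough to consider a lazy centered irreducible measure on $\bar G$ with finite second moment. We will find $v\in W$ and $t_k\in\Gamma$ satisfying condition (1) of Theorem \ref{thm:criterion}, with
$$|t_k|\le C2^{k/3}\ \text{ if $\Gamma$ is nilpotent},\qquad|t_k|\le C(k+1)\ \text{ otherwise}.$$
Lemma \ref{lem:polytv} then gives condition (2), with $(\alpha,\beta)=(1/3,2/5)$ or $(1/8,1/4)$ respectively, and the theorem follows.

Put $D=\Gamma$ if $\Gamma$ is nilpotent, and $D=[\Gamma,\Gamma]$ otherwise. Let $1=Z_0\subset Z_1\subset\cdots$ be the upper central series of $D$. Its terms are normal in $\Gamma$. Its factors are free abelian of finite rank, since $D$ is finitely generated, nilpotent and torsion-free.

Choose $v\in W\setminus\{0\}$ whose annihilator $P$ in the Noetherian ring $\Z[Z_1]$ is maximal among annihilators of non-zero elements. Then $P$ is prime. Let $\K$ be the field of fractions of $\Z[Z_1]/P$, and $\chi:Z_1\to\K^*$ the natural character. The $Z_1$-module generated by $v$ is isomorphic to $R_\chi$. We claim that
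\begin{equation}\label{eq:infinite}
\chi(A)\text{ is infinite whenever }1\ne A\subset Z_1\text{ is normal in }\Gamma.
\end{equation}
Indeed, if $\chi(A)$ had finite order $r$, the non-trivial normal subgroup $\{a^r:a\in A\}$ would fix $v$.

\medskip
\emph{Case 1: $\Gamma$ is nilpotent.} Take $x\in Z_2\setminus Z_1$ and $y\in\Gamma$ with $z=[x,y]\ne e$. The element $z$ is central, and by \eqref{eq:infinite} the number $q=\chi(z)$ is not a root of unity. Since $Z_1$ is central, $P$ annihilates $\Z[\Gamma]v$. So $\Gamma$ acts linearly on $\K\otimes_{R_\chi}\Z[\Gamma]v$. The image of $v$ in this space is non-zero, and $z$ acts as the scalar $q$.

We claim that one of the families $(x^iv)_{i\in\Z}$, $(y^iv)_{i\in\Z}$ is linearly independent over $\K$. This is the simplest case of Bernstein's inequality for quantum tori; compare \cite{MP}. If both families are dependent, both span finite-dimensional spaces. Since $x^iy^jv$ is proportional to $y^jx^iv$, the span $V$ of all $x^iy^jv$ is then finite-dimensional. It is non-zero and invariant under $x$ and $y$. Taking the determinant of $[x,y]$ on $V$ gives $q^{\dim V}=1$, a contradiction.

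Exchanging $x$ and $y$ if necessary, assume that the $x^iv$ are independent. By Lemma \ref{lem:places} and Remark \ref{rem:lacunary}, the powers of $q^N$ are dissociated for some $N\geq1$. Hence the family $x^iz^{Nj}v$, $(i,j)\in\Z^2$, is dissociated. Put
$$t_{3l}=x^{2^l},\qquad t_{3l+1}=z^{N4^l},\qquad t_{3l+2}=z^{2N4^l}.$$
Condition (1) of Theorem \ref{thm:criterion} holds. Since $z^{4^l}=[x^{2^l},y^{2^l}]$, we have $|t_k|\le C2^{k/3}$.

\medskip
\emph{Case 2: $\Gamma$ is not virtually nilpotent.} Some $g\in\Gamma$ has an eigenvalue $\lambda$ with $|\lambda|>1$ on some factor $Z_{j+1}/Z_j$. Otherwise all such eigenvalues would be roots of unity, by Kronecker's theorem. A finite index subgroup of the abelian group $\Gamma/D$ would then act unipotently on all the factors, and $\Gamma$ would be virtually nilpotent. Choose a subgroup $L\subset Z_{j+1}/Z_j$, invariant under $g$, on which the characteristic polynomial of $g$ is the minimal polynomial of $\lambda$.

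For $i\ge1$ and $y\in D$, the map $u\mapsto[u,y]$ induces a homomorphism $Z_{i+1}/Z_i\to Z_i/Z_{i-1}$. No non-trivial element lies in the kernels of all these homomorphisms. Composing $j$ of them, we obtain a non-trivial homomorphism $\phi:L\to Z_1$; for $j=0$ it is the inclusion. For fixed $u\in L$, the element $g^nu$ of $L$ has a lift $g^n\tilde ug^{-n}$ of length $O(n+1)$. Therefore
\begin{equation}\label{eq:short}
|\phi(g^nu)|=O(n+1).
\end{equation}
By \eqref{eq:infinite}, applied to the normal closure of $\phi(L)$, some conjugate of $\phi(L)$ has infinite image under $\chi$. Replacing $v$ by a translate, which conjugates $\chi$, we may assume that $\psi=\chi\circ\phi$ has infinite image.

Let $\mathbf e\in L\otimes\C$ be a $\lambda$-eigenvector of $g$ with algebraic coordinates. Its Galois conjugates span $L\otimes\C$. So no non-zero homomorphism $L\to\Z$, extended linearly, vanishes on $\mathbf e$. Some such homomorphism factors through $\psi$. By Lemma \ref{lem:places}, there is thus an absolute value $w$ such that $\ell=\log|\psi(\cdot)|_w$ satisfies $\ell(\mathbf e)\ne0$.

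Let $m_n$ be the maximum of $|\ell(g^nu)|$ over $u$ in a fixed basis of $L$. Then $m_n\ge c|\lambda|^n$, and $m_{n+1}\le C_0m_n$ for some $C_0\ge1$. Put $R=\max(m_0,2C_0)+1$, and let $n(k)$ be the first $n$ with $m_n\ge R^{k+1}$. Then $n(k)=O(k+1)$, and there is a basis element $u_k$ such that
$$R^{k+1}\le|\ell(g^{n(k)}u_k)|\le C_0R^{k+1}.$$
Put $t_k=\phi(g^{n(k)}u_k)\in Z_1$. By \eqref{eq:short}, $|t_k|\le C(k+1)$.

Consider the products of the $t_i$ over two different finite sets of indices, and let $k$ be the largest index belonging to only one of the sets. The values of $\log|\chi(\cdot)|_w$ on these two products differ by at least
$$R^{k+1}-C_0(R+\dots+R^k)\ge R^{k+1}/2\ge1.$$
By Remark \ref{rem:lacunary}, the images under $\chi$ of all such products are dissociated in $R_\chi\cong\Z[Z_1]v$. So condition (1) of Theorem \ref{thm:criterion} holds, and the proof is complete.\qed

\end{document}
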